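\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\uu}{\underline{u}}
\newcommand{\ou}{\overline{u}}
\newcommand{\rb}{\bar\rho}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Fluctuations of jump discontinuities in monotone particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

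\begin{abstract}
When the flux of a driven particle system is not concave, the density profile issued from step initial data has jumps adjacent to rarefaction fans. We show that such a jump fluctuates on the scale $t^{1/3}$, and that its limit law is a weighted difference of two independent GSE Tracy--Widom variables. If one side is empty, the first particle has GSE fluctuations. We prove this for attractive nearest-neighbour processes in which particles move only to less occupied sites, with arbitrary rates. No exact formulas are known for this family, which includes driven annihilation $A+B\to\emptyset$. More generally, we prove it for every monotone finite-range growth model in which the phases adjacent to the jump satisfy the KPZ conjecture. This addresses a universality question of Barraquand and Corwin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

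This paper determines the fluctuations of a jump discontinuity that borders a rarefaction fan. A driven particle system on $\Z$ started from step initial data develops such jumps when its flux is not concave. They are not ordinary shocks, since the characteristics run alongside the jump instead of into it. Inside a fan, the KPZ scaling theory \cite{Spo12} predicts fluctuations of order $t^{1/3}$ with the GUE Tracy--Widom law, but it says nothing about a jump. Barraquand and Corwin \cite{BC16} met one at the first particle of an exactly solvable exclusion process, and asked whether its fluctuations are universal. The question has three parts:
\begin{enumerate}
\item Is the scale always $t^{1/3}$?
\item Does the limit law depend on the microscopic rules at the jump?
\item What replaces the law of the first particle when both sides carry particles?
\end{enumerate}
We show that in a monotone system the two adjacent phases decide the answers. If they are in the KPZ class, each of them sees the other as a hard wall, whatever happens between them. The scale is $t^{1/3}$, and each side contributes an independent GSE Tracy--Widom variable.

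\subsection{Downhill processes}\label{sec:downhill}

Fix $M\ge2$. A \emph{downhill process} is a Markov process on $\{0,\dots,M\}^{\Z}$ in which a particle jumps from $x$ to $x+1$ at rate $R(\eta_x,\eta_{x+1})$, and from $x$ to $x-1$ at rate $L(\eta_x,\eta_{x-1})$. The rates $R(k,l)$ and $L(k,l)$ are nondecreasing in $k$, nonincreasing in $l$, and zero for $k\le l$. We also ask that
$$\gamma_k:=R(k+1,k)-L(k+1,k)>0,\qquad 0\le k<M.$$
The rates are otherwise arbitrary. We use the step initial condition $\eta_x=M\mathbf 1_{x\le0}$, and write $h(t,x)$ for the number of particles strictly to the right of $x$. Reading the $\eta_x$ as gaps gives an exclusion process in which each particle moves towards its larger gap, as in the repulsion processes of \cite{Kra13}.

On configurations with values in $\{k,k+1\}$ the dynamics is ASEP. The flux is therefore
$$j(\rho)=\gamma_k(\rho-k)(k+1-\rho),\qquad k\le\rho\le k+1,$$
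and it is not concave. The limiting density profile is read from the concave envelope of $j$, and each segment of the envelope produces a jump. Consider a line $\rho\mapsto J+v\rho$ that lies above the graph of $j$ and meets it at exactly two densities $\rho_1>\rho_2$. If one of them is $0$ or $M$, assume that the line is not tangent there. For generic $\gamma_k$, every segment of the envelope is of this type. The density then drops from $\rho_1$ to $\rho_2$ at $x=vt$. To locate the jump microscopically, fix $\rho\in(\rho_2,\rho_1)$ and let $X(t)$ be any minimizer of $x\mapsto h(t,x)+\rho x$. Set
$$\Gamma(\rho)=\big(\gamma_k(\rho-k)^2(k+1-\rho)^2\big)^{1/3},\qquad k\le\rho\le k+1.$$

\begin{theorem}\label{thm:downhill}
For every downhill process and every jump as above, as $t\to\infty$,
$$\frac{X(t)-vt}{t^{1/3}}\ \Longrightarrow\ \frac{\Gamma(\rho_2)\chi_2-\Gamma(\rho_1)\chi_1}{\rho_1-\rho_2},$$
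where $\chi_1$ and $\chi_2$ are independent with distribution function $F_{\rm GSE}$. If $\rho_2=0$, the position $x_1(t)$ of the first particle satisfies
$$\lim_{t\to\infty}\PP\left(\frac{x_1(t)-vt}{\rho_1^{-1}\Gamma(\rho_1)\,t^{1/3}}\ge x\right)=F_{\rm GSE}(-x).$$
\end{theorem}

The normalization of $F_{\rm GSE}$ is recalled in Section \ref{sec:prelim}. The limit does not involve the rates $R(k,l)$ and $L(k,l)$ with $k\ge l+2$, although these are the rates that act at the jump.

\begin{example}
Take $M=2$, and call a site with two particles an $A$ and a site with none a $B$. The $A$'s drift to the right, the $B$'s drift to the left, and they annihilate at rate $R(2,0)$ when they meet. Suppose $L=0$ and $R(2,1)=R(1,0)=1$, so that $\rho_1=3/2$, $\rho_2=1/2$ and $v=0$. For every reaction rate $R(2,0)\ge1$, the rightmost $A$ and the leftmost $B$ are asymptotically at $2^{-4/3}t^{1/3}(\chi_2-\chi_1)$. If instead $\gamma_0<(3-2\sqrt2)\gamma_1$, the density drops from $\sqrt2$ to $0$ and the second statement of the theorem applies.
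\end{example}

Let us recall what was known. At ordinary shocks of TASEP with deterministic initial data, the limits involve two independent GUE or GOE variables \cite{FN15,FGN19}. The GSE law arises at the boundary of exactly solvable half-space models \cite{BR01,BBCS18b,He24}. Baik, Barraquand, Corwin and Suidan \cite{BBCS18a} found it for the first particle of facilitated TASEP, through an exact mapping to such a model. Theirs is the closest earlier result. No such mapping is available here. Jumps adjacent to fans have been studied at the hydrodynamic level in \cite{BGRS06,BNTT16,SSS26}. We know of no earlier limit theorem for a jump between two fans.

\begin{remark}
Theorem 1.3 of \cite{BC16} asserts GUE fluctuations for the first particle of the MADM exclusion process, and \cite{BBCS18a} infers that the law depends on the model. That process has unbounded jumps and is not covered here. We note, however, that the contour integral formula of \cite[Section 3.2]{BC16} cannot hold when left jumps are allowed. By duality, the first moment $\EE[q^{x_n(t)+n}]$ solves the backward equation of a two-sided walk on $n\ge1$, with boundary value $0$ at $n=0$. The integral solves the same equation on all of $\Z$ with initial data $\mathbf 1_{n\ge1}$, so it is positive at $n=0$ for $t>0$. We therefore do not regard that assertion as evidence against universality.
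\end{remark}

\subsection{Universality and barriers}

Theorem \ref{thm:downhill} is a special case of a result about all finite-range growth models that preserve the order of height functions. It is stated precisely as Theorem \ref{thm:main}, which also gives the joint law at several times and the shape of the interface near the jump.

\begin{theorem}\label{thm:intro}
Consider a monotone growth model whose flux has a nondegenerate jump from $\rho_1$ to $\rho_2$. Assume that the model satisfies the KPZ conjecture at $\rho_1$, in the form of convergence to the directed landscape with tail bounds. Assume that it also does so at $\rho_2$, or that $\rho_2$ is the empty state and is slower than the jump. Then the conclusions of Theorem \ref{thm:downhill} hold, with $\Gamma(\rho_i)$ replaced by the constant of the KPZ scaling at $\rho_i$.
\end{theorem}

The hypotheses concern each phase separately and say nothing about the region between them. For downhill processes they follow from the work of Aggarwal, Corwin and Hegde on ASEP \cite{ACH24a,ACH24b}. We do not prove them for models without solvable phases, such as that of \cite{BNTT16}. For these, Theorem \ref{thm:intro} reduces the question to the KPZ conjecture in the bulk.

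The proof has four steps.
\begin{enumerate}
\item We restrict the directed landscape to paths that stay on one side of a line, and identify the resulting law as GSE (Lemma \ref{lem:GSE}).
\item By monotonicity, the interface lies above the evolutions of both phases. Hence each phase forbids the paths of the other to cross the jump. This gives a lower bound on $h$.
\item We build a deterministic barrier that the interface does not cross (Proposition \ref{prop:barrier}). It shows that neither phase invades the other, and that the jump is slaved to the heights at a small distance on either side.
\item With the barrier as a boundary condition, every path that avoids the jump gives an upper bound on $h$. The two bounds match.
\end{enumerate}

Two features of the argument may be useful elsewhere.
\begin{itemize}
\item The barrier controls all length scales from $t^{2/9}$ to $t^{2/3}$ at once, with no logarithmic loss at the largest one. We use neither invariant measures nor second-class particles.
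\item The dynamics has no variational formula, since its flux is neither convex nor concave. Paths appear only in the limit, one phase at a time.
\end{itemize}
First-contact arguments and half-relaxed limits are borrowed from the theory of monotone schemes for viscosity solutions \cite{BS91}. A half-space directed landscape was constructed from exact formulas in \cite{DZ26}. We do not use it.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} treats the directed landscape with a wall. Section \ref{sec:models} defines monotone growth models, states the general theorem and deduces Theorem \ref{thm:downhill}. Section \ref{sec:barrier} constructs the barrier. Section \ref{sec:asymptotics} proves the general theorem and two technical lemmas.

\section{Preliminaries on the directed landscape with a wall}\label{sec:prelim}

Let $\cL(x,s;y,t)$ be the directed landscape \cite{DOV22}. It satisfies the reverse triangle inequality. Its law is invariant under translations, spatial reflection and $1:2:3$ scaling. By \cite[Corollary 10.7]{DOV22}, there is an almost surely finite $C$ such that, for $0\le s<t\le1$,
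\begin{equation}\label{eq:shape}
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le C(t-s)^{1/3}\log^2\frac{2+|x|+|y|}{t-s}.
\end{equation}
For $a\in\R$, $s<t$ and $n$ a power of $2$, put $t_k=s+k(t-s)/n$ and
$$\chi^{(n)}(a;s,t)=\max\Big\{\sum_{k=1}^n\cL(x_{k-1},t_{k-1};x_k,t_k)\ :\ x_0=x_n=a,\ x_k\ge a\Big\}.$$
This quantity is nonincreasing in $n$. Call its limit $\chi(a;s,t)$, and write $\chi(t)=\chi(0;0,t)$. By the symmetries of $\cL$,
\begin{equation}\label{eq:scaling}
\chi(a;s,t)\overset{d}{=}(t-s)^{1/3}\chi(1).
\end{equation}

\begin{lemma}\label{lem:optimizer}
Fix $a$ and $0\le s<t\le1$. Almost surely, for all large $n$, every maximizer in $\chi^{(n)}(a;s,t)$ satisfies $|x_k-x_{k-1}|\le n^{-1/7}$ and $|x_k|\le n^{2/5}$. Moving each $x_k$ by at most $n^{-10}$ changes the sum by $o(1)$.
\end{lemma}
\begin{proof}
Compare a maximizer with the constant sequence. By \eqref{eq:shape},
$$n\sum_k(x_k-x_{k-1})^2\le C'n^{2/3}\log^2\big(n+\max_k|x_k|\big).$$
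The left side is at least $\max_k(x_k-a)^2$, and both bounds follow. By \cite[Proposition 10.5]{DOV22} and the Borel--Cantelli lemma, $\cL$ plus its parabola is H\"older-$1/3$ in space on the region concerned, with constant at most $n$ for large $n$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:GSE}
The variable $\chi(1)$ has distribution function $F_{\rm GSE}$.
\end{lemma}
\begin{proof}
Consider last passage percolation on $\Z^2$ with i.i.d.\ exponential weights. Rescale it in the usual way, with the diagonal as time axis and $(N,N)$ at time $1$. Let $G_N$ be the rescaled passage time, and $G_N^+$ its restriction to paths in the half-plane $x\ge0$. We use three known facts.
\begin{enumerate}
\item[(i)] There is a coupling in which $G_N\to\cL$ locally uniformly, and geodesics with converging endpoints converge along subsequences to geodesics of $\cL$ \cite{DV21}.
\item[(ii)] $G^+_N(0,0;0,1)$ converges in law to $F_{\rm GSE}$ \cite[Theorem 1.4]{BBCS18b}. This fixes our normalization of $F_{\rm GSE}$.
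\item[(iii)] The best weight of a path from $(0,0)$ to $(0,1)$ that leaves $\{|x|\le b\}$ tends to $-\infty$ in probability as $b\to\infty$, uniformly in large $N$. Between points at time distance $\e$ and spatial distance $O(\e^{2/3})$, the best weight within a strip of width $c\e^{2/3}$ has negative part $O(\e^{1/3})$ in $L^1$. See \cite[Section 4]{BGZ21}.
\end{enumerate}
By (ii) and (iii), the positions of the half-plane geodesic at the times $k/n$ are tight. By (i), the GSE law is then stochastically smaller than $\chi^{(n)}(0;0,1)$ for every $n$, and hence than $\chi(1)$. In particular $\chi(1)$ is finite.

Conversely, fix $\delta>0$ and put $s=\delta^{3/2}$. Join $(0,0)$ to $(\delta,s)$ through the points $(2^{-k}\delta,(2^{-k}\delta)^{3/2})$. By (iii), the negative part of $G_N^+(0,0;\delta,s)$ is $O(\delta^{1/2})$ in $L^1$. The same holds for $G_N^+(\delta,1-s;0,1)$. Next take a maximizer in $\chi^{(n)}(\delta;s,1-s)$. For large $n$, Lemma \ref{lem:optimizer} and \eqref{eq:shape} show that the geodesics of $\cL$ between its consecutive points stay in $\{x\ge\delta/2\}$. By (i),
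$$\liminf_{N\to\infty}G_N^+(\delta,s;\delta,1-s)\ge\chi(\delta;s,1-s).$$
Concatenate the three pieces, use \eqref{eq:scaling}, and let $\delta\to0$.
\end{proof}

These statements also apply to $\Gamma\cL(x/\beta,s;y/\beta,t)$ for constants $\Gamma,\beta>0$. The process $\chi(\cdot)$ is then multiplied by $\Gamma$.

\section{Monotone growth models}\label{sec:models}

\subsection{Definition and comparison principle}

A \emph{configuration} is a function $h:\Z\to\Z$ with $0\le h(x-1)-h(x)\le M$. The \emph{step} is $M\max(-x,0)$. It is the largest configuration with $h(0)=0$.

\begin{definition}
A \emph{monotone growth model} is given by finitely many maps on configurations, each with a rate. Each map preserves the pointwise order and commutes with the addition of constants. For some $r_0$, it reads and changes only the values in $[-r_0,r_0]$. Its translates are applied at the rings of independent Poisson clocks.
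\end{definition}

We use the same clocks for all initial conditions and call the resulting trajectories \emph{solutions}. Ordered solutions stay ordered. We need a local form of this fact in a frame moving at speed $v$. Throughout the paper,
$$y=x-vs.$$

\begin{lemma}\label{lem:comparison}
Let $h,h'$ be solutions whose clocks agree in the box $\{s_0\le s\le s_1,\ |y-y_0|\le d\}$. Suppose that $h\le h'$ on the bottom of the box, and on its sides $\{d-3r_0\le|y-y_0|\le d\}$ for $s<s_1$. Then $h\le h'$ in the rest of the box.
\end{lemma}
\begin{proof}
Finitely many clocks ring in the box. A ring that changes a site away from the sides reads only sites of the box. A site enters the interior only through the sides. Induct over the rings.
\end{proof}

\subsection{The KPZ conjecture and the general theorem}

A function of $m$ \emph{decays rapidly} if it is $O(m^{-p})$ for every $p$. A continuous function $j$ on $[0,M]$ is the \emph{flux} of the model if the following holds for every $\rho$. The solution started from $\lfloor-\rho x\rfloor$ satisfies $h(t,0)/t\to j(\rho)$ in probability, and $\PP(h(t,0)>(j(\rho)+\e)t)$ decays rapidly in $t$ for every $\e>0$.

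A \emph{jump} is a pair $\rho_1>\rho_2$ together with a line $J+v\rho$, such that
$$g(\rho):=J+v\rho-j(\rho)$$
vanishes at $\rho_1$ and $\rho_2$ and is positive elsewhere on $[0,M]$. The two flat solutions are
$$\Lambda_i(s,x)=j(\rho_i)s-\rho_ix=Js-\rho_iy.$$

\begin{definition}\label{def:KPZ}
We call $\rho_i$ a \emph{KPZ density} if $j$ is $C^2$ near $\rho_i$ with $j''(\rho_i)<0$, and if there are densities $0\le\rho_i^-<\rho_i<\rho_i^+\le M$ and constants $\Gamma_i,\beta_i,C_1>0$ with the properties below. The \emph{wedge} is the configuration $\lfloor\max(-\rho_i^+x,-\rho_i^-x)\rfloor$. It may be started from any space-time point, which we call its tip. A solution $h$ is rescaled to
$$(t,\mathsf y)\mapsto T^{-1/3}(\Lambda_i-h)\big(Tt,\lfloor vTt+T^{2/3}\mathsf y\rfloor\big).$$
\begin{enumerate}
\item[(K1)] Take finitely many wedges, with tips at rescaled times and positions $(s,\mathsf x)$ and at rescaled height $0$. At any finite set of later times $t$, the rescaled solutions converge jointly in law, locally uniformly in $\mathsf y$, to
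$$\cL_i(\mathsf x,s;\mathsf y,t):=\Gamma_i\cL(\mathsf x/\beta_i,s;\mathsf y/\beta_i,t).$$
Moreover, let $f$ be bounded and Lipschitz, and start at time $Ts$ from $\lfloor\Lambda_i-T^{1/3}f(T^{-2/3}y)\rfloor$. The rescaled solution at time $t$ converges in law, locally uniformly, to $\sup_{\mathsf x}[f(\mathsf x)+\cL_i(\mathsf x,s;\cdot,t)]$.
\item[(K2)] For $\tau,m\ge1$, the solution started from the wedge at the origin satisfies
\begin{align}
(h-\Lambda_i)(s,x)&\ge C_1^{-1}\min(y^2/\tau,|y|)-m\tau^{1/3}&&\text{for all }x\text{ and }s\in[0,\tau],\label{eq:Klow}\\
(h-\Lambda_i)(s,x)&\le C_1y^2/\tau+m\tau^{1/3}&&\text{for all }x\text{ and }s\in[\tau/2,\tau],\label{eq:Kup}
\end{align}
outside an event whose probability decays rapidly in $m$, uniformly in $\tau$.
\end{enumerate}
\end{definition}

The last limit in (K1) is the KPZ fixed point \cite{MQR21}. The KPZ scaling theory predicts that $\Gamma_i^3=\frac12|j''(\rho_i)|A(\rho_i)^2$, where $A(\rho)$ is the integrated covariance of the stationary state \cite{Spo12}, \cite[Section 4]{BC16}.

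\begin{definition}\label{def:empty}
We call $\rho_2$ \emph{empty} if $\rho_2=0$, the zero configuration is fixed by the dynamics, and the following holds for some $\rb\in(0,\rho_1)$ and $v'<v$. For the solution started from $\lfloor\rb\max(-x,0)\rfloor$, the probability that $h(t,\lfloor v't\rfloor)>0$ decays rapidly in $t$. In this case $J=0$ and $\Lambda_2=0$, and we set $\Gamma_2=0$.
\end{definition}

\begin{theorem}\label{thm:main}
Consider a monotone growth model with flux $j$ and a jump $(\rho_1,\rho_2)$, started from the step. Assume that $\rho_1$ is a KPZ density, and that $\rho_2$ is either a KPZ density or empty. Let $\chi_1(\cdot)$ and $\chi_2(\cdot)$ be independent copies of $\chi(\cdot)$. Then, jointly for finitely many $t>0$ and locally uniformly in $z$,
\begin{equation}\label{eq:main}
\frac{h\big(Tt,\lfloor vTt+zT^{1/3}\rfloor\big)-JTt}{T^{1/3}}\ \Longrightarrow\ \max_{i=1,2}\big(-\rho_iz-\Gamma_i\chi_i(t)\big).
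\end{equation}
Jointly with this, for fixed $\rho\in(\rho_2,\rho_1)$, any minimizer $X(t)$ of $h(t,x)+\rho x$ satisfies
$$\frac{X(Tt)-vTt}{T^{1/3}}\ \Longrightarrow\ \frac{\Gamma_2\chi_2(t)-\Gamma_1\chi_1(t)}{\rho_1-\rho_2}.$$
If $\rho_2$ is empty, the same holds for $x_1(t)=\min\{x:h(t,x)=0\}$.
\end{theorem}

\subsection{Application to downhill processes}

\begin{lemma}\label{lem:ASEP}
Consider ASEP with right and left rates $R>L\ge0$, and put $\gamma=R-L$. For $\rho\in(0,1)$ and $v=\gamma(1-2\rho)$, property {\rm(K2)} holds with $\rho^-=0$ and $\rho^+=1$.
\end{lemma}

This is proved in Section \ref{sec:lemmas}.

\begin{proof}[Proof of Theorem \ref{thm:downhill}]
For each threshold $u>0$, raise $h(0)$ by one if $R(\eta_0,\eta_1)\ge u$. This map preserves order. Indeed, if $h\le h'$ and $h(0)=h'(0)$, then $\eta_0\le\eta_0'$ and $\eta_1\ge\eta_1'$. Left jumps are treated in the same way. Finitely many thresholds reproduce the rates, so a downhill process is a monotone growth model. On configurations with $\eta\in\{k,k+1\}^{\Z}$, the function $h(x)+kx$ evolves as the height function of ASEP under the basic coupling.

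Flat configurations of integer density are frozen. For $\rho\in(k,k+1)$, the law of large numbers with speed $j(\rho)$ is the hydrodynamic limit of ASEP. A flat configuration lies below the ASEP step placed on it at $-j'(\rho)t$. Hence the upper deviations decay rapidly, by Lemma \ref{lem:ASEP}. So $j$ is the flux.

If $\rho_i\in(0,M)$, then $j(\rho_i)>0$ because the line lies above the graph. Thus $\rho_i\in(k,k+1)$ for some $k$, and we take $\rho_i^-=k$ and $\rho_i^+=k+1$. The first part of (K1) is the convergence of colored ASEP to the directed landscape \cite{ACH24a}. The second part is its convergence to the KPZ fixed point from general initial data \cite{ACH24b}. Both hold in every direction inside the fan, with $\Gamma_i=\Gamma(\rho_i)$. Property (K2) is Lemma \ref{lem:ASEP}.

If $\rho_2=0$, then $\rho_1>1$ and $v>\gamma_0$. Take $\rb=1$ and $v'\in(\gamma_0,v)$. Let $\kappa=L(1,0)/R(1,0)$, and let $S_t$ be the walk with right and left rates $R(1,0)$ and $L(1,0)$. For ASEP, $\EE[\kappa^{h(t,x)}]$ solves the forward equation of this walk, with the convention $0^0=1$. For step data this gives $(1-\kappa)\PP(h(t,x)>0)\le\PP(S_t>x)$. Hence $\rho_2$ is empty.

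The case $\rho_1=M$ reduces to the case $\rho_2=0$ by the symmetry $\eta_x\mapsto M-\eta_{-x}$. Theorem \ref{thm:main} and Lemma \ref{lem:GSE} finish the proof.
\end{proof}

\section{A barrier for the jump}\label{sec:barrier}

We work under the hypotheses of Theorem \ref{thm:main}. We call the case of two KPZ densities \emph{two-sided}, and put $\rb=(\rho_1+\rho_2)/2$ in that case. In the \emph{empty} case, $\rb$ is given by Definition \ref{def:empty}. Set $\Delta=\rho_1-\rb$.

Let $d(\rho)$ be the distance from $\rho$ to $\{\rho_1,\rho_2\}$ in the two-sided case, and to $\rho_1$ in the empty case. Choose $c_0\le1/(4C_1)$ such that $g\ge c_0d^2$ on $[0,M]$, or on $[\rb/2,M]$ in the empty case.

\subsection{Construction}

In the moving frame, a flat interface of density $\rho$ grows at speed $J-g(\rho)$. A barrier can therefore afford curvature wherever its slope differs from $\rho_1$ and $\rho_2$. For $l\ge0$, $S>0$ and $r=\sqrt{1+Y^2}$, define
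\begin{align*}
\varphi(S,Y)&=-\rb Y+\Delta r-2\Delta\big(r^{1/4}-l^{1/4}\big)+A\frac{(r-l)^2}{S}+BS^{1/7},\\
\sigma(S,Y)&=r^{-3/4}+\frac{|r-l|}{S}+S^{-3/7}.
\end{align*}
In the empty case we use these formulas for $Y\le0$ only. For $Y>0$ we put $\varphi(S,Y)=\varphi(S,0)-\rb Y$ and $\sigma(S,Y)=\sigma(S,0)$.

\begin{lemma}\label{lem:calculus}
Take $A\ge4C_1$ large, then $c_1$ small, then $B$ large. There are $c,C>0$ such that the following hold whenever $S\ge(l+2)/c_1$.
\begin{enumerate}
\item[(a)] With $\rho=-\partial_Y\varphi$, we have $d(\rho)\le C\sigma$, $|\partial_S\varphi|\le C\sigma^2$ and $\partial_S\varphi+c_0d(\rho)^2\ge c\sigma^2$.
\item[(b)] We have $|\partial_Y^2\varphi|\le C$. On the box $|Y'-Y|\le\frac12\sigma^{-4/3}$, $|S'-S|\le\frac12\sigma^{-7/3}$,
$$|\partial_Y^2\varphi|\le C\sigma^{7/3},\qquad|\partial_Y\partial_S\varphi|\le C\sigma^{10/3},\qquad|\partial_S^2\varphi|\le C\sigma^{13/3}.$$
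\item[(c)] For all $Y$, or all $Y\le0$ in the empty case,
$$\varphi\ge-\rb Y+\Delta|Y|+\frac A4\,\frac{(|Y|-l)^2}{S}+\frac B4S^{1/7}.$$
\end{enumerate}
\end{lemma}

The proof is in Section \ref{sec:lemmas}. Given $K\ge1$ and the time horizon $T$, set
$$\ell_0=K^{4/3}T^{2/9}.$$
Take $s_*\ge0$, $|y_*|\le T^{2/3}$, $0\le\ell\le T^{2/3}$ and $H_*\in\R$. With $l=\ell/\ell_0$, the \emph{barrier} is
\begin{equation}\label{eq:barrier}
\Phi(s,x)=Js+H_*+\ell_0\,\varphi\Big(\frac{s-s_*}{\ell_0},\frac{y-y_*}{\ell_0}\Big).
\end{equation}
In the empty case we require $H_*=0$, and we replace $\Phi$ by $\max(\Phi,1/2)$.

\subsection{Two good events}

For $\xi$ a power of $2$ with $\xi\le2T^{1/3}$, put $\tau_\xi=\xi^{-8/3}T$. Consider the tips on the grid of mesh $\frac12\tau_\xi\times\tau_\xi^{2/3}$ in the region $0\le s\le T$, $|y|\le\xi^2T^{2/3}$, with positions rounded to $\Z$. There are $O(\xi^7)$ of them. Let $\mathcal G_K$ be the event that, for all $\xi\ge K^{4/7}$, the wedges of the KPZ densities at all these tips satisfy \eqref{eq:Klow} and \eqref{eq:Kup} with $\tau=\tau_\xi$ and $m=\xi^{1/9}$. By (K2),
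$$\PP(\mathcal G_K)\to1\quad\text{as }K\to\infty,\text{ uniformly in }T.$$

Next put $\tau_0=\lceil T^{1/9}\rceil$. Fix a small $\e$ and a large integer $C_2$, both chosen below. Let $\mathcal E_T$ be the event that the following hold for all integers $s_0\le T$ and $|x|\le T^2$, and all $\tau\in[\tau_0,C_2\tau_0+1]$. Here $C_*$ depends only on the model.
\begin{enumerate}
\item[(E1)] Two solutions that are ordered on $[x-C_*\tau,x+C_*\tau]$ at time $s_0$ are ordered at $(s_0+\tau,x)$.
\item[(E2)] For $\rho\in\e\Z\cap[0,M]$, the solution started at time $s_0$ from $\lfloor-\rho\,\cdot\rfloor$ is at most $(j(\rho)+\e)\tau-\rho x$ at $(s_0+\tau,x)$.
\item[(E3)] In the empty case, the solution started at time $s_0$ from $\lfloor\rb\max(x-\cdot\,,0)\rfloor$ vanishes to the right of $x+v'\tau$ at time $s_0+\tau$. Here $v'<v$ has been slightly increased.
\item[(E4)] For $\tau_0\le s\le T$, the solution started from the step is at most $C_*s+M|y|$. In the empty case it is at most $C_*s$ for $y\ge0$, and it vanishes for $y\ge C_*s$.
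\end{enumerate}
We have $\PP(\mathcal E_T)\to1$. Items (E1) and (E4) are standard Poisson estimates. Items (E2) and (E3) at integer $\tau$ follow from the hypotheses by a union bound over polynomially many events. They extend to all $\tau$ because, with probability tending to one, in any unit of time no height in the region changes by more than $T^{1/20}$ and no influence travels farther than $T^{1/20}$.

\subsection{The interface stays below the barrier}

\begin{proposition}\label{prop:barrier}
There is $K_0$ such that the following holds on $\mathcal G_K\cap\mathcal E_T$, for $K\ge K_0$ and $T$ large. Let $h$ be a solution and $\Phi$ a barrier, and let $s_1\ge(\ell+2\ell_0)/c_1$. If $h\le\Phi$ for $s\in[s_*+s_1,s_*+2s_1]$, then $h\le\Phi$ for $s\in[s_*+s_1,T]$.
\end{proposition}
\begin{proof}
Suppose not. Let $s\ge s_*+2s_1$ be the infimum of the times at which the inequality fails, and let $x$ be the leftmost maximizer of $(h-\Phi)(s,\cdot)$. The maximizers stay in a bounded set, because $\Phi$ grows quadratically or, on the empty side, is eventually constant. By right continuity, $h(s,x)\ge\Phi(s,x)$. We will show that $h(s,x)<\Phi(s,x)$, using that $h\le\Phi$ before time $s$.

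Let $\rho=-\partial_Y\varphi$ and $\sigma$ be evaluated at $(s,x)$. Since $x$ is a maximizer and $|\partial_Y^2\varphi|\le C$, the density $\rho$ is within $C/\ell_0$ of $[0,M]$. Hence $\sigma\le C$ and $|x|\le T^2$. We distinguish three cases, according to a small constant $\sigma_0$ chosen in the first one.

\smallskip
\textbf{Case 1: $\sigma\le\sigma_0$.} By Lemma \ref{lem:calculus}(a), $\rho$ is within $C\sigma$ of a KPZ density $\rho_i$. We have $\sigma\ge(\ell_0/T)^{3/7}=K^{4/7}T^{-1/3}$. Let $\xi$ be the power of $2$ in $[\sigma T^{1/3},2\sigma T^{1/3})$, and put $\tau=\tau_\xi$. Up to constant factors,
$$\frac{\xi^{1/9}\tau^{1/3}}{\sigma^2\tau}=\frac{\tau^{2/3}}{\sigma\tau}=\xi^{-1/9},\qquad\frac{\tau}{\ell_0\sigma^{-7/3}}=K^{-4/3}\xi^{-1/3},\qquad\sigma^2\tau\ge\xi^{1/3}.$$
In this case $o(\cdot)$ refers to $K\to\infty$. Thus the errors in (K2), the rounding to the grid and the integer parts all contribute $o(\sigma^2\tau)$.

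Write $\Psi=\Phi-\Lambda_i$ as a function of $(s,y)$. Let $p=\partial_y\Psi$ and $q=\partial_s\Psi$ at our point. By Lemma \ref{lem:calculus}(a),
$$|p|\le C\sigma,\qquad|q|\le C\sigma^2,\qquad q+c_0p^2\ge c\sigma^2.$$
For any fixed $D$, Lemma \ref{lem:calculus}(b) gives
\begin{equation}\label{eq:affine}
\Psi(s',y')=\Psi(s,y)+q(s'-s)+p(y'-y)+o(\sigma^2\tau)
\end{equation}
for $s-\tau\le s'\le s$ and $|y'-y|\le2D\sigma\tau$. These times all exceed $s_*+s_1$.

Choose a grid point $(s_0,y_0)$ with $s-s_0\in[\tau/2,\tau]$ and $y_0=y-p\tau/(2C_1)+O(\tau^{2/3})$. It is one of the tips in $\mathcal G_K$, since $|y-y_*|\le\ell+\sigma T$. Let $h'$ be the solution started from the wedge with this tip, placed at height $\Phi(s_0,y_0)+o(\sigma^2\tau)$. The last term is taken large enough to absorb the error in \eqref{eq:affine}.

We compare $h$ and $h'$ in the box $s_0\le s'\le s$, $|y'-y_0|\le D\sigma\tau$. On the bottom, $h'\ge\Phi\ge h$, provided $C\sigma_0\le\min(\rho_i^+-\rho_i,\rho_i-\rho_i^-)$. On the sides, if $D\sigma_0\le1$, then \eqref{eq:Klow} and \eqref{eq:affine} give
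$$h'-\Phi\ge\big(C_1^{-1}D^2-C(1+D)-o(1)\big)\sigma^2\tau.$$
Fix $D$ so large that this is positive and that $(s,y)$ is interior to the box. Then fix $\sigma_0$. Lemma \ref{lem:comparison} gives $h(s,x)\le h'(s,x)$. By \eqref{eq:Kup} and \eqref{eq:affine},
\begin{align*}
h'(s,x)-\Phi(s,x)&\le-q(s-s_0)+p(y_0-y)+C_1\frac{(y-y_0)^2}{\tau}+o(\sigma^2\tau)\\
&\le-(q+c_0p^2)(s-s_0)+o(\sigma^2\tau),
\end{align*}
where we used $c_0\le1/(4C_1)$. This is negative for large $K$.

\smallskip
In the empty case, let $y_c(s)=y_*+\ell_0\varphi(S,0)/\rb$ be the point where the linear part of the barrier reaches height $0$. Its speed is bounded, and is at least $-Ac_1^2/\rb$. We take $c_1$ so small that this exceeds $-(v-v')/2$.

\smallskip
\textbf{Case 2: $\sigma>\sigma_0$, and in the empty case $y\le y_c(s)-C_3\tau_0$.} Put $s_0=\lfloor s\rfloor-\tau_0$, and pick $\rho'\in\e\Z\cap[0,M]$ within $2\e$ of $\rho$. For $C_3$ large, $\Phi$ is given by \eqref{eq:barrier} on the interval in (E1). Since $\tau_0=o(\ell_0)$, it is affine there up to $o(\tau_0)$, by Lemma \ref{lem:calculus}(b). So at time $s_0$, on this interval, $h$ lies below a flat configuration of density $\rho'$ which is within $C\e\tau_0$ of $\Phi$. By (E1) and (E2),
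$$h(s,x)-\Phi(s,x)\le-\big(\partial_S\varphi+g(\rho')-C\e\big)\tau_0\le-(c\sigma_0^2-C'\e)\tau_0.$$
Fix $\e$ so that this is negative.

\smallskip
\textbf{Case 3: the empty case with $\sigma>\sigma_0$ and $y>y_c(s)-C_3\tau_0$.} Since $h$ is nonincreasing in $x$, the leftmost maximizer satisfies $y\le y_c(s)+1$. Put $s_0=\lfloor s\rfloor-C_2\tau_0$. By Lemma \ref{lem:calculus}(c), the linear part of the barrier has length at least $c\ell_0$, which is much larger than $\tau_0$. So at time $s_0$, on the interval in (E1), $h$ lies below the configuration in (E3) with its corner at $y_c(s_0)+O(1)$. At time $s$ the solution issued from that configuration vanishes to the right of
$$y_c(s_0)-(v-v')(s-s_0)+O(1)\le y_c(s)-\tfrac13(v-v')C_2\tau_0.$$
For $C_2$ large, this region contains $y$. Hence $h(s,x)\le0<\Phi(s,x)$.
\end{proof}

\begin{corollary}\label{cor:apriori}
On $\mathcal G_K\cap\mathcal E_T$, for $K\ge K_0$ and $T$ large, the solution started from the step satisfies
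$$h(s,x)\le\max(\Lambda_1,\Lambda_2)(s,x)+C_K\Big(T^{1/3}(s/T)^{1/7}+\frac{y^2}{s}\Big),\qquad\frac{2\ell_0}{c_1}\le s\le T.$$
In the empty case, moreover, $h(s,x)=0$ for $y\ge C_KT^{1/3}$.
\end{corollary}
\begin{proof}
Take $s_*=y_*=\ell=H_*=0$ and $s_1=2\ell_0/c_1$. If $B$ is large, then (E4) and Lemma \ref{lem:calculus}(c) give $h\le\Phi$ for $s\in[s_1,2s_1]$. Apply Proposition \ref{prop:barrier}, and note that $\ell_0S^{1/7}=K^{8/7}T^{1/3}(s/T)^{1/7}$.
\end{proof}

\section{Asymptotic analysis}\label{sec:asymptotics}

\subsection{Proof of Theorem \ref{thm:main}}

By scaling we may assume that all times $t$ in the statement are at most $1$. It suffices to prove convergence along a subsequence of any given sequence $T\to\infty$. For a KPZ density $\rho_i$, set
$$u_i^T(t,\mathsf y)=T^{-1/3}(\Lambda_i-h)\big(Tt,\lfloor vTt+(-1)^iT^{2/3}\mathsf y\rfloor\big).$$
Thus $\mathsf y>0$ is the side of the jump occupied by phase $i$. We use the same orientation for all rescaled solutions of that phase. Note that rescaling reverses the order of solutions.

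\smallskip
\textbf{Step 1: a coupling.} Let $\omega$ be the clocks. Let $\omega_1$ consist of the clocks of $\omega$ in $\{y<0\}$ and of fresh clocks elsewhere. Let $\omega_2$ consist of the clocks of $\omega$ in $\{y\ge0\}$ and of other fresh clocks elsewhere. Then $\omega_1$ and $\omega_2$ are independent copies of $\omega$.

Fix a countable subfield of $\R$ containing the times in the statement. All rescaled tips and times below belong to it. Let $\mathcal F$ be the countable set of piecewise linear functions that have rational vertices and are constant near $\pm\infty$. For each $i$, consider the following random objects:
\begin{itemize}
\item the rescaled solutions issued from wedges, under $\omega$ and under $\omega_i$;
\item the rescaled solutions issued from the elements of $\mathcal F$, under $\omega$;
\item for each of these wedges and each duration, the least $m$ for which \eqref{eq:Klow} and \eqref{eq:Kup} hold;
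\item the least integer $K\ge K_0$ for which $\mathcal G_K\cap\mathcal E_T$ holds, or $\infty$ if there is none.
\end{itemize}
This countable family is tight, and the last item is finite in the limit. By Skorokhod's theorem, we may assume that all its members converge almost surely along a subsequence. The limits of the constants $m$ still have rapidly decaying tails.

Call $\cL_i$ the landscape obtained from the wedges under $\omega$, and $\cL_i'$ the one obtained under $\omega_i$. Then $\cL_1'$ and $\cL_2'$ are independent. The limit of the solution issued from $f\in\mathcal F$ dominates $\sup_{\mathsf x}[f(\mathsf x)+\cL_i(\mathsf x,s;\cdot,t)]$, by comparison with wedges. By (K1) the two have the same law, so they are equal. Let $\hat\chi_i$ and $\hat\chi_i'$ be the functionals of Section \ref{sec:prelim} built from $\cL_i$ and $\cL_i'$. In the empty case put $\hat\chi_2=0$.

We now fix a sample point. The step dominates both wedges. By \eqref{eq:Klow}, there is a finite $m_0$ such that, for large $T$,
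\begin{equation}\label{eq:up}
u_i^T(t,\mathsf y)\le m_0-C_1^{-1}\min(\mathsf y^2,T^{1/3}|\mathsf y|),\qquad t\le1,\ \mathsf y\in\R.
\end{equation}
By Corollary \ref{cor:apriori}, for every $\delta>0$ and large $T$,
\begin{equation}\label{eq:down}
u_i^T(t,\mathsf y)\ge-C_K(t^{1/7}+\mathsf y^2/t),\qquad\delta\le t\le1,\ \mathsf y\ge0.
\end{equation}
Let $\ou_i(t,\mathsf y)$ and $\uu_i(t,\mathsf y)$ be the upper and lower limits of $u_i^T(t,\mathsf y')$ as $T\to\infty$ and $\mathsf y'\to\mathsf y$.

\smallskip
\textbf{Step 2: the other phase is a wall.} We claim that
\begin{equation}\label{eq:wall}
\ou_i(t,0)\le\hat\chi_i(t).
\end{equation}
Apply \eqref{eq:up} to the other phase, or use $h\ge0$ if that phase is empty. This gives $u_i^T(t,\mathsf y)\le m_0+1-(\rho_1-\rho_2)T^{1/3}|\mathsf y|$ for $\mathsf y<0$. Hence $\ou_i(t,\mathsf y)=-\infty$ for $\mathsf y<0$. Also $\ou_i(0,0)\le0$, and $\ou_i(0,\mathsf y)=-\infty$ for $\mathsf y\ne0$.

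Let $s<s'$, and take $f\in\mathcal F$ with $f>\ou_i(s,\cdot)$. By \eqref{eq:up} and compactness, $u_i^T(s,\cdot)$ lies below $f$ by a positive margin for large $T$. Monotonicity gives
$$\ou_i(s',\mathsf y)\le\sup_{\mathsf x}\,[f(\mathsf x)+\cL_i(\mathsf x,s;\mathsf y,s')].$$
Let $f$ decrease to the upper semicontinuous function $\ou_i(s,\cdot)$. By \eqref{eq:shape},
$$\ou_i(s',\mathsf y)\le\sup_{\mathsf x\ge0}\,[\ou_i(s,\mathsf x)+\cL_i(\mathsf x,s;\mathsf y,s')].$$
Iterating along the times $kt/n$ gives $\ou_i(t,0)\le\hat\chi_i^{(n)}(0;0,t)$. Let $n\to\infty$.

\smallskip
\textbf{Step 3: paths that avoid the jump.} Let $\delta$ be a small negative power of $2$. Consider a tip $(s,\mathsf x)$ with $s,\mathsf x\ge\delta$, and a duration $\tau\le1-s$. Let $w^T$ be the rescaled solution issued from this wedge under $\omega_i$, and let $m$ be its limiting constant. Suppose that
\begin{equation}\label{eq:condition}
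\frac{\delta^2}{5C_1\tau}-m\tau^{1/3}>m_0+C_K\Big(1+\frac{(\mathsf x+\delta)^2}{s}\Big).
\end{equation}
Then, for every $\e'>0$ and large $T$,
\begin{equation}\label{eq:step}
u_i^T\ge\uu_i(s,\mathsf x)-\e'+w^T\quad\text{on }[s,s+\tau]\times[\mathsf x-\delta/3,\mathsf x+\delta/3].
\end{equation}
To see this, apply Lemma \ref{lem:comparison} in the box of half-width $\delta/2$, where $\omega$ and $\omega_i$ agree. On the bottom, $w^T\le o(1)-cT^{1/3}|\mathsf y-\mathsf x|$. So the inequality holds near $\mathsf x$ by the definition of $\uu_i$, and elsewhere by \eqref{eq:down}. On the sides it follows from \eqref{eq:Klow}, \eqref{eq:up}, \eqref{eq:down} and \eqref{eq:condition}. In particular,
\begin{equation}\label{eq:steplimit}
\uu_i(s+\tau,\mathsf y)\ge\uu_i(s,\mathsf x)+\cL_i'(\mathsf x,s;\mathsf y,s+\tau),\qquad|\mathsf y-\mathsf x|\le\delta/4.
\end{equation}

Divide $[\delta,t-\delta]$ into $n$ equal steps, and consider the tips at these times with positions in $n^{-10}\Z\cap[\delta,n]$. By the Borel--Cantelli lemma, all their constants $m$ are at most $n$ once $n$ is large. Then \eqref{eq:condition} holds whenever $\mathsf x\le2n^{2/5}$. Take a maximizer in $\hat\chi_i'^{(n)}(\delta;\delta,t-\delta)$, and round it up to this grid. By Lemma \ref{lem:optimizer}, the inequality \eqref{eq:steplimit} applies to each of its steps. Sum these inequalities, let $n\to\infty$, and use \eqref{eq:down} at $(\delta,\delta)$. We obtain
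\begin{equation}\label{eq:paths}
Z_i(\delta):=\uu_i(t-\delta,\delta)\ \ge\ \hat\chi_i'(\delta;\delta,t-\delta)-2C_K\delta^{1/7}.
\end{equation}
By \eqref{eq:up} and \eqref{eq:down}, $Z_i(\delta)$ stays bounded as $\delta\to0$. In the empty case put $Z_2(\delta)=0$.

\smallskip
\textbf{Step 4: the jump follows its two sides.} We claim that, for small $\delta$ and locally uniformly in $z$,
\begin{equation}\label{eq:slaved}
\limsup_{T\to\infty}\frac{h(Tt,\lfloor vTt+zT^{1/3}\rfloor)-JTt}{T^{1/3}}\le\max_i\big(-\rho_iz-Z_i(\delta)\big)+C\delta^{1/7}.
\end{equation}
Here $C$ depends on the sample point but not on $\delta$.

Use the tip $(t-\delta,\delta)$ with $\tau=\delta^3$. By the Borel--Cantelli lemma, its constant $m$ is at most $\delta^{-1/2}$ for small $\delta$, and then \eqref{eq:condition} holds. By \eqref{eq:step} and \eqref{eq:Kup},
\begin{equation}\label{eq:tips}
u_i^T(s,\mathsf y)\ge Z_i(\delta)-2\delta^{1/2}-C_1\delta^{-3}(\mathsf y-\delta)^2
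\end{equation}
for $|\mathsf y-\delta|\le\delta/3$ and $s-(t-\delta)\in[\delta^3/2,\delta^3]$.

Put $a_i=(3\delta^{1/2}-Z_i(\delta))T^{1/3}$ for a KPZ density, and $a_2=0$ in the empty case. Take the barrier with $s_*=(t-\delta)T$ and $\ell=\delta T^{2/3}$. Let $y_*$ be the point where $\Lambda_1+a_1$ and $\Lambda_2+a_2$ cross, and let $Js+H_*$ be their common value there. Then $y_*=O(T^{1/3})$, and $H_*=0$ in the empty case.

Let $s_1=\delta^3T/2$. We check that $h\le\Phi$ for $s-s_*\in[s_1,2s_1]$. At these times Lemma \ref{lem:calculus}(c) gives
$$\Phi\ge\max_i(\Lambda_i+a_i)+C_1\frac{(|y-y_*|-\ell)^2}{\delta^3T},$$
for $y\le y_*$ at least, and for all $y$ in the two-sided case. Where $\big||y|-\ell\big|\le\ell/3$, this dominates $h$ by \eqref{eq:tips}. Elsewhere, the last term is at least $c\,\delta^{-3}\max(\delta,T^{-2/3}|y|)^2T^{1/3}$, so $\Phi$ exceeds the bound of Corollary \ref{cor:apriori} when $\delta$ is small. It remains to treat $y>y_*$ in the empty case. There $h\le CT^{1/3}$, and $h=0$ for $y\ge C_KT^{1/3}$. On the other hand $\Phi\ge c\,\delta^{-1}T^{1/3}-\rb(y-y_*)$, which suffices for small $\delta$.

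By Proposition \ref{prop:barrier}, $h\le\Phi$ at time $Tt$. At that time, for $y=O(T^{1/3})$, the formula for $\varphi$ gives
$$\Phi\le\max_i(\Lambda_i+a_i)+\big(2\Delta K\delta^{1/4}+A\delta+BK^{8/7}\delta^{1/7}+o(1)\big)T^{1/3}.$$
In the empty case this is checked for $y\le y_*$, and to the right of $y_*$ we use that $h$ is nonincreasing. This proves \eqref{eq:slaved}. In the empty case we also obtain
\begin{equation}\label{eq:first}
x_1(Tt)-vTt\le\big(-Z_1(\delta)/\rho_1+C\delta^{1/7}\big)T^{1/3}.
\end{equation}

\smallskip
\textbf{Step 5: the bounds match.} By \eqref{eq:wall}, the lower limit of the ratio in \eqref{eq:slaved} is at least $\max_i(-\rho_iz-\hat\chi_i(t))$, locally uniformly in $z$. Take $z$ very negative for $i=1$, and very positive for $i=2$. Comparing with \eqref{eq:slaved} and using \eqref{eq:paths}, we get for each KPZ density
$$\hat\chi_i'(\delta;\delta,t-\delta)-C\delta^{1/7}\le Z_i(\delta)\le\hat\chi_i(t)+C\delta^{1/7}.$$
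By \eqref{eq:scaling}, the left side converges in law to $\hat\chi_i(t)$ as $\delta\to0$. It is also bounded above by $\hat\chi_i(t)+o(1)$ almost surely. Hence it converges to $\hat\chi_i(t)$ in probability, and so does $Z_i(\delta)$.

This has two consequences. First, $\hat\chi_i(t)$ is a function of $\cL_i'$ for each $t$. So the processes $\hat\chi_1$ and $\hat\chi_2$ are independent, with the laws of $\Gamma_1\chi$ and $\Gamma_2\chi$. Second, letting $\delta\to0$ along a subsequence in \eqref{eq:slaved} shows that the ratio converges almost surely to $\max_i(-\rho_iz-\hat\chi_i(t))$. This proves \eqref{eq:main}.

By \eqref{eq:up}, $h\ge\max(\Lambda_1,\Lambda_2)-(m_0+1)T^{1/3}$ everywhere. So the minimizers of $h+\rho x$ lie within $O(T^{1/3})$ of $vTt$. After rescaling they converge to the corner of the limit, which is at $(\hat\chi_2(t)-\hat\chi_1(t))/(\rho_1-\rho_2)$. In the empty case, \eqref{eq:main} bounds $x_1$ from below and \eqref{eq:first} bounds it from above. \qed

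\subsection{Proofs of the technical lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:calculus}]
Put $\theta=|Y|/r$, $z=(r-l)/S$ and $w=2Az-\frac\Delta2r^{-3/4}$. Then
$$\partial_Y\varphi=-\rb+\frac Yr(\Delta+w),\qquad\partial_S\varphi=-Az^2+\frac B7S^{-6/7}.$$
Take $A\ge16/c_0$ and $c_1\le\min(1,\Delta/(8A))$. Then $\Delta+w\ge0$, and so
$$d(\rho)=|2A\theta z-\alpha|,\qquad\alpha:=\theta\tfrac\Delta2r^{-3/4}+(1-\theta)\Delta.$$
Since $1-\theta\le r^{-2}$, we have $\frac\Delta2r^{-3/4}\le\alpha\le\frac{3\Delta}2r^{-3/4}$. The first two bounds in (a) follow.

For the third bound, note that $\theta<1/2$ forces $r<2$, and hence $A|z|\le\Delta/8\le\alpha/4$. Suppose first that $A|z|\le\alpha/4$, or that $\theta\ge1/2$ and either $z<0$ or $Az\ge2\alpha$. Then $d(\rho)\ge\frac12\max(A|z|,\alpha)$, so that
$$c_0d(\rho)^2\ge2Az^2+c_0\alpha^2/8.$$
In the remaining case, $\alpha/4<Az<2\alpha$. Since $z\le r/S$, this gives $r^{7/4}\ge cS$. Thus $\alpha$ and $z$ are $O(S^{-3/7})$, and $\frac B{14}S^{-6/7}\ge2Az^2+\alpha^2$ for large $B$. In both cases (a) holds.

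Differentiating again gives
$$|\partial_Y^2\varphi|\le C(r^{-7/4}+S^{-1}),\qquad|\partial_Y\partial_S\varphi|\le C|z|/S,\qquad|\partial_S^2\varphi|\le C(z^2/S+S^{-13/7}).$$
We have $r\ge\sigma^{-4/3}$ and $S\ge\sigma^{-7/3}$. Hence on the box in (b), $r$ and $S$ change by at most a factor $2$, and $|z|\le3\sigma$. This proves (b). In the empty case $\varphi$ is $C^1$ across $Y=0$, and the bounds for $Y>0$ are those at $Y=0$.

Finally, Young's inequality gives, for large $B$,
$$2\Delta(r^{1/4}-l^{1/4})\le2\Delta(r-l)_+^{1/4}\le\frac A2\frac{(r-l)^2}S+\frac B2S^{1/7}.$$
Since $(r-l)^2\ge\frac12(|Y|-l)^2-1$, this proves (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ASEP}]
Use the coordinates $(s,y)$. Let $H(P;Q)$ be the height at $Q$ of the ASEP started from a step at $P$, minus $\Lambda(Q-P)$, where $\Lambda$ is the flat solution of density $\rho$. The step is maximal, so
\begin{equation}\label{eq:subadd}
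H(P;Q)\le H(P;P')+H(P';Q)
\end{equation}
whenever the three points are ordered in time.

\smallskip
\textbf{One-point bounds.} There is $\e>0$ such that, for $Q-P=(s,y)$ with $s\ge1$ and $|y|\le\e s$,
\begin{equation}\label{eq:onepoint}
\PP\Big(\Big|H(P;Q)-\frac{y^2}{4\gamma s}\Big|>ms^{1/3}\Big)\le Ce^{-cm}.
\end{equation}
For TASEP this follows from the tail bounds of \cite{LR10}. For $\kappa=L/R>0$ we use the identity of Borodin and Olshanski \cite{BO17}. It provides a random set $\mathcal Z\subset\Z$, whose law depends only on $x$ and $\gamma s$, such that for $\zeta>0$
$$\EE\prod_{i\ge0}\frac1{1+\zeta\kappa^{h(s,x)+i}}=\EE\prod_{z\in\mathcal Z}\frac1{1+\zeta\kappa^z}.$$
Letting $\kappa\to0$ shows that $\min\mathcal Z$ has the law of the TASEP height at time $\gamma s$. Take $\zeta=\kappa^{-n}$. Each product is at least $1-C\kappa^k$ if its smallest exponent, $h(s,x)$ or $\min\mathcal Z$, is at least $n+k$. It is at most $\kappa^k$ if that exponent is at most $n-k$. So both tails transfer from TASEP to ASEP. Since heights are $1$-Lipschitz, \eqref{eq:onepoint} also gives, for every $y$,
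\begin{equation}\label{eq:oneup}
\PP\big(H(P;Q)>Cy^2/s+ms^{1/3}\big)\le Ce^{-cm}.
\end{equation}

\smallskip
\textbf{Chaining.} A \emph{cell} is a rectangle $[0,2\tau]\times[a,a+\tau^{2/3}]$. Take two cells at horizontal offset $i\tau^{2/3}$. We claim that, outside probability $Ce^{-cm}$,
\begin{equation}\label{eq:cells}
H(P;Q)\le C(i^2+m)\tau^{1/3}
\end{equation}
for all $P$ in the first cell and $Q$ in the second with time gap at least $\tau/2$.

For $k\ge5$ with $\tau_k=2^{-k}\tau\ge1$, use the grid of mesh $\tau_k\times\tau_k^{2/3}$. Approximate $Q$ by a grid point $Q_k$ that precedes it by a time in $[2\tau_k,3\tau_k)$. Approximate $P$ by a grid point $P_k$ that follows it by such a time. Consecutive approximants are at time distance between $\tau_k/2$ and $2\tau_k$, and at horizontal distance $O(\tau_k^{2/3})$. There are $O(4^k)$ possible pairs of them. By \eqref{eq:oneup}, all the corresponding increments are at most $C(m+k)\tau_k^{1/3}$, outside probability $Ce^{-cm}$. The two increments that remain when $\tau_k$ is of order one are bounded by a constant plus the number of rings at one site in a bounded time. These are at most $Cm\tau^{1/3}$ with the same probability. Apply \eqref{eq:oneup} to the finitely many pairs $(P_5,Q_5)$, and sum using \eqref{eq:subadd}. This proves \eqref{eq:cells}.

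\smallskip
\textbf{Conclusion.} Let $O$ be the origin. Using \eqref{eq:cells} with $m+|i|$ in place of $m$, and summing over $i$, proves \eqref{eq:Kup}.

For \eqref{eq:Klow}, let $Q=(s,y)$ with $s\le\tau$ and $|y|\le\e\tau$. Let $i$ be $y\tau^{-2/3}$ rounded towards zero, and put $Q^*=(2\tau,i\tau^{2/3})$. Apply \eqref{eq:subadd}, and then \eqref{eq:onepoint} and \eqref{eq:cells} with $m+|i|$. Outside probability $Ce^{-cm}$, for all such $Q$,
$$H(O;Q)\ge H(O;Q^*)-H(Q;Q^*)\ge\Big(\frac{i^2}{8\gamma}-C(m+|i|)\Big)\tau^{1/3}\ge c\,\frac{y^2}\tau-C'm\tau^{1/3}.$$
For $2^{k-1}<|y|/(\e\tau)\le2^k$ with $k\ge1$, use this bound with $2^k\tau$ in place of $\tau$, and with $m_k=2^{-k/3}m+c'(2^k\tau)^{2/3}$ in place of $m$. For small $c'$ it gives $H(O;Q)\ge c''|y|-C'm\tau^{1/3}$. Since $m_k\ge c(m^{2/3}+2^{2k/3})$, the exceptional probabilities sum to at most $Ce^{-cm^{2/3}}$.
\end{proof}

\end{document}
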